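# Parabolic subgroups of complex braid groups: negative curvature and the curve graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** González-Meneses and Marin, and Garnier for $B(G_{31})$, proved that the parabolic subgroups of a complex braid group are closed under intersection. We show that the proper parabolic subgroups of an irreducible complex braid group are attached to the points of a CAT(−1) space on which the group acts cocompactly. This yields their closure and intersection theorems without case distinction. It also proves the conjecture that the curve graph is Gromov hyperbolic, in every type, including $G_{31}$ and the Artin groups of spherical type. The main step is that the universal ramified cover of a complex reflection arrangement is CAT(0).

## 1. Introduction

Consider an irreducible complex reflection group $W<\mathrm U(V)$ of rank $n=\dim V$, its hyperplane complement $X$, and its braid group $B=\pi_1(X/W)$. González-Meneses and Marin [GM] defined the *parabolic subgroups* of $B$ as its local fundamental groups. Equivalently, they are the stabilizers of the components of the preimage of $U\cap X$ in the universal cover $\widetilde X$, where $U$ is a small ball about a point of $V$. They proved that intersections of parabolic subgroups are parabolic, and that an element has the same parabolic closure as its nonzero powers. Their Garside-theoretic proof left out $G_{31}$, which Garnier [Gar] treated with a Garside groupoid and computer calculations. The intersection property has since been announced for all Artin groups [OAI].

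The *curve graph* $\Gamma$ has the proper irreducible parabolic subgroups as vertices. Two distinct vertices are adjacent if one contains the other, or if they commute and intersect trivially. Adjacency is characterized in [GM, Gar]. Our main result concerns the global geometry of $\Gamma$.

**Theorem** (Theorem 3.6). *For every irreducible complex reflection group of rank at least $3$, the curve graph is connected, Gromov hyperbolic and of infinite diameter.*

Hyperbolicity was conjectured in [CGGW] for real groups and in [GM] in general. It was known in type $A$ [MM], in type $B$ [CC], for $G(de,e,n)$ with $d>1$ [GM], and for groups having the same discriminant as one of these. Rank $2$ is treated in [GM]. To our knowledge all other cases are new, among them $D_n$, $E_6,E_7,E_8$, $G(e,e,n)$ and $G_{31}$. Infinite diameter was known for real groups [AC, CW].

We deduce this from the following strengthening of the closure and intersection theorems.

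**Theorem** (Theorem 3.2 and Lemma 3.3). *If $n\geq2$, then $B$ acts cocompactly by isometries on a complete CAT(−1) space $Y$. The stabilizer of each $p\in Y$ contains a distinguished subgroup $B_p$, and the $B_p$ are exactly the proper parabolic subgroups. For each such subgroup $P$, the set $\{p\mid P\subset B_p\}$ is the fixed set of $P$, and is therefore convex.*

The two theorems of [GM, Gar] follow by a short induction (Corollary 3.4). The curvature of $Y$ is controlled by a one-parameter version of the next statement.

**Theorem** (Theorem 2.12). *The completion of $\widetilde X$ for the Euclidean length metric is CAT(0).*

For real groups this is Conjecture 1.4 of Allcock [All], who shows that it implies the Charney–Davis conjecture on Deligne complexes. For complex groups it is a case of part (a) of the ramification conjecture of Panov and Petrunin, who proved it in rank $2$ [PP].

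Here is the strategy. Couwenberg, Heckman and Looijenga [CHL], extending the type $A$ picture of Deligne–Mostow and Thurston, deform the Euclidean metric through flat cone metrics with angle $2\pi(1-\kappa)$ along the hyperplanes. Their unit spheres collapse as $\kappa$ approaches a critical value. Just beyond that value, $\mathbb P(X)$ becomes complex hyperbolic. In Section 2 we prove that the collapse is monotone: after Moser's change of coordinates [Mos], no length increases. Bowditch's theory of short loops [Bo1] then gives the CAT(0) property by induction on the rank. Section 3 passes to the hyperbolic range. Ramified covers were used for orthogonal complex hyperbolic arrangements in [ACT], and intersections of parabolic subgroups were studied through fixed sets in [CMV].

## 2. Ramified covers of Dunkl cones

This section proves the CAT(0) theorem for the whole family of cone metrics. Hermitian forms are linear in the first variable, and $C$ denotes various positive constants.

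### 2.1. Dunkl metrics

Let $\mathcal A$ be the set of reflecting hyperplanes and $\Sigma$ their union. For $H\in\mathcal A$, let $\alpha_H$ be a linear equation of $H$, and let $\pi_H$ be the orthogonal projection onto $H^\perp$. By Schur's lemma, $\sum\pi_H=\nu\cdot\mathrm{id}$ with $\nu=|\mathcal A|/n$. The *Dunkl connection*
$$\nabla=d-\kappa\Omega,\qquad \Omega=\sum_{H}\frac{d\alpha_H}{\alpha_H}\,\pi_H,$$
on $TX$ is flat and torsion-free for every $\kappa\in\mathbb C$ [CHL, §2]. Write $u*u'=\Omega(u)u'$, which is a symmetric product. The Euler field $E(x)=x$ satisfies $E*u=\nu u$, so
$$\nabla E=a\cdot\mathrm{id},\qquad\text{where } a:=1-\kappa\nu .$$

**Theorem 2.1** [CHL, §3]. *Let $n\geq2$. There is a family $h=h_\kappa$ ($\kappa\geq0$) of nonzero, $W$-invariant, $\nabla$-parallel Hermitian forms on $TX$, real-analytic in $\kappa$, such that $h_0$ is the inner product of $V$. The form $h$ is positive definite for $\kappa<1/\nu$. For $\kappa=1/\nu$ it is positive semidefinite with kernel $\mathbb CE$.*

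For $n=1$ we take $h=|x|^{-2\kappa}|dx|^2$. We write $|\cdot|_h$ for the norm defined by $h$ on vectors and covectors, and $|\cdot|$ for the Euclidean norm. For $a\neq0$, put $Z=E/a$ and $\phi=h(Z,Z)$. Since $\nabla Z=\mathrm{id}$, the field $Z$ is the position vector in suitable flat coordinates. For a constant vector $u$ we get
$$\partial\phi=h(\cdot,Z),\qquad \partial_u\bar\partial_u\phi=h(u,u),\qquad \partial_u^2\phi=-\kappa\,\partial\phi(u*u).\tag{1}$$
Moreover $h_{tx}=|t|^{2a-2}h_x$ and $\phi(tx)=|t|^{2a}\phi(x)$. For $0\le\kappa<1/\nu$, the manifold $(X,h)$ is the Riemannian cone over $S_\kappa=\{x\in X\mid\phi(x)=1\}$.

### 2.2. Local structure

Assume $n\geq2$ and let $x_0\neq0$. Its stabilizer is a product $W_1\times\dots\times W_k$ of irreducible reflection groups, and $V=V_0\oplus V_1\oplus\dots\oplus V_k$ with $V_0$ the fixed space. We write $\mathcal A_i,\nu_i,h^i,Z_i,\phi_i$ for the objects attached to $W_i$ and the same $\kappa$.

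We have $\nu_i<\nu$. Indeed $\sum_{\mathcal A_i}\pi_H\le\sum_{\mathcal A}\pi_H$, and equality on $V_i$ would make $W$ reducible. In particular $\nu>1$. Let $\kappa^+\in(1/\nu,1]$ be the least of the numbers $1/\nu_i$ as $x_0$ and $i$ vary.

Linearizations like the following appear in [CHL, §2] and [dBP]. We give a proof because we need the dependence on $\kappa$.

**Proposition 2.2.** *Let $I=[0,\kappa_1]$ with $\kappa_1<\kappa^+$. On a fixed neighborhood of $x_0$ there are holomorphic charts $y=F(x)\in V$, analytic in $\kappa\in I$, with $F(x_0)=0$ and $dF(x_0)=\mathrm{id}$. They commute with the stabilizer of $x_0$, preserve each hyperplane through $x_0$, and give*
$$h=h^0+\sum_{i\geq1} c_ih^i,\qquad E=x_0+a\Big(y_0+\sum_{i\geq1} Z_i\Big).\tag{2}$$
*Here $h^0$ is a constant Hermitian form on $V_0$, the $c_i$ are real, and both are analytic in $\kappa$.*

*Proof.* Write $\Omega=\Omega'+\Omega''$, where $\Omega'$ is the sum over the hyperplanes through $x_0$. Then $\nabla'=d-\kappa\Omega'$ is the product of the trivial connection on $V_0$ and the Dunkl connections of the $W_i$. Degrees will refer to the field $E_0=x-x_0$.

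The endomorphism $N=\Omega'(E_0)$ is $0$ on $V_0$ and $\nu_i$ on $V_i$, and it commutes with $\Omega'$. For $\kappa$ in a complex neighborhood of $I$, the eigenvalues of $\kappa N$ and $\kappa\operatorname{ad}N$ have modulus less than $1$. Looking at the term of lowest degree gives:

(∗) a holomorphic vector field that vanishes at $x_0$ and is parallel for $\nabla$ or $\nabla'$ is zero.

For the same reason the Fuchsian equation $E_0G=\kappa[N,G]+\kappa\Omega''(E_0)G$ has a unique solution with $G(x_0)=1$ that is holomorphic in $(\kappa,x)$. Put $\Theta=dG-\kappa\Omega G+\kappa G\Omega'$. Flatness and $\Theta(E_0)=0$ give
$$\mathcal L_{E_0}\Theta=\kappa[N,\Theta]+\kappa\Omega''(E_0)\Theta .$$
The form $\Theta$ is a sum of homogeneous rational forms of degrees $m\geq1$, and the lowest one satisfies $m\Theta_m=\kappa[N,\Theta_m]$. Hence $\Theta=0$, that is, $G$ carries $\nabla'$ to $\nabla$.

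In particular $Gx_0$ is a parallel field. By (∗), $E-Gx_0$ is zero when $a=0$. So $Z'=(E-Gx_0)/a$ is holomorphic in $(\kappa,x)$, vanishes at $x_0$, and satisfies $\nabla Z'=\mathrm{id}$.

Put $\xi=G(1-\kappa N)G^{-1}Z'$. Since $\nabla\xi$ is parallel, the flow of $\xi$ preserves $\nabla$. Since $\nabla\xi$ has no pole, $\xi$ is tangent to the hyperplanes through $x_0$. The linear part of $\nabla_{E_0}Z'=E_0$ shows that $\xi=E_0+O(|x-x_0|^2)$.

The maps $e^t(\exp(-t\xi)-x_0)$ therefore converge, as $t\to+\infty$, to the Poincaré linearization $F$ of $\xi$. They are equivariant and preserve the hyperplanes through $x_0$. They carry $\nabla$ to its rescalings about $x_0$, which converge to $\nabla'$. Thus $F_*\nabla=\nabla'$. By (∗), $F$ carries $Gx_0$ to $x_0$ and $Z'$ to $y_0+\sum Z_i$.

For small $\kappa$, the monodromy representations $V_1,\dots,V_k$ of the local braid group are irreducible, nontrivial and pairwise non-isomorphic, while $V_0$ is trivial. Schur's lemma gives the formula for $h$, and analyticity extends it to $I$. ∎

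For $a\ne0$, formula (2) gives
$$\phi=h^0\Big(\frac{x_0}a+y_0,\frac{x_0}a+y_0\Big)+\sum c_i\phi_i(y_i).\tag{3}$$
Let $0\le\kappa<1/\nu$. By induction on the rank, $\phi$ extends continuously in $(\kappa,x)$ to all $x\in V$ and is positive away from $0$. Likewise the completion of $(X,h)$ is $V$, and its bounded subsets have finite volume.

Let $\widehat V$ be the completion of $(\widetilde X,h)$. It is the Euclidean cone over the completion $\widehat S_\kappa$ of the universal cover of $S_\kappa$.

**Lemma 2.3.** *Near a point above $x_0$, the space $\widehat V$ is isometric to the cone $V_0\times\prod\widehat V_i$ near $(x_0/a,0,\dots,0)$, with the factors scaled as in (2). The isometry carries $Z$ to the position vector.*

*Proof.* For a small ball $U$ about $x_0$, the map $\pi_1(U\cap X)\to\pi_1(X)$ is injective, because it becomes an isomorphism after filling in the hyperplanes that miss $x_0$. So each component of the preimage of $U\cap X$ is its universal cover. Now apply (2). ∎

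At $\kappa=1/\nu$, Theorem 2.1 shows that $c_i>0$ and that $h^0$ is semidefinite with kernel $\mathbb Cx_0$. So $h^0(\cdot,x_0)=a\beta$, with $\beta\in V_0^*$ analytic in $\kappa$, and (3) becomes
$$\phi=\frac{\beta(x_0)}a+2\operatorname{Re}\beta(y_0)+h^0(y_0,y_0)+\sum c_i\phi_i(y_i).\tag{4}$$

**Lemma 2.4.** *The function $a\phi$ extends continuously to $[0,\kappa^+)\times(V\setminus0)$. At $\kappa=1/\nu$ it is a positive constant, equal to $\beta(x_0)$ for every $x_0$.*

*Proof.* By (4), we only have to exclude that this nonnegative constant is $0$. In that case (4) would extend $\phi$ itself to $\kappa=1/\nu$. The extension is continuous and scale invariant on $V\setminus0$, with Levi form $h\geq0$ on $X$. It is thus plurisubharmonic and attains its maximum. So it is constant, which contradicts $h\neq0$. ∎

### 2.3. A convexity inequality

We now compare $\partial_u^2\phi$ with $h(u,u)$. Call $(x,u)\in X^2$ *generic* if $x$ and $u$ span a plane that meets the flats of codimension $2$ only at $0$. The next lemma is a Hodge–Riemann computation. It is a matrix analogue of the positivity of the area deficit of a flat plane with cone points of positive curvature [Thu].

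**Lemma 2.5.** *Let $n\ge2$ and $0<\kappa<1/\nu$. Let $(x,u)$ be generic, and put $\eta(z)=h_{x+zu}(u,u)$. Then*
$$\lim_{R\to\infty}\int_{|z|>1/R}\frac{\eta(z)-\eta(0)}{|z|^{2+2a}}\,dA(z)\le0 .$$

*Proof.* By homogeneity, the substitution $z=1/\zeta$ turns the integral into
$$J(R)=\int_{|\zeta|<R}h_{u+\zeta x}(u,u)\,dA(\zeta)-\frac\pi aR^{2a}h_x(u,u).$$
We work on the line $\zeta\mapsto u+\zeta x$, where
$$\nabla=\frac{\partial}{\partial\zeta}-\kappa\sum_H\frac{\pi_H}{\zeta-\zeta_H}$$
with distinct poles $\zeta_H$.

Since $\kappa$ and $a$ are not integers, the Fuchsian equation $\nabla s=u$ has a holomorphic solution near each $\zeta_H$ that vanishes there. It also has a meromorphic solution $\zeta u/a+O(1)$ near $\infty$. Let $s_0$ be a smooth section agreeing with these solutions near these points.

The $V^*$-valued function $h(\cdot,u-\nabla s_0)$ is smooth with compact support. Its Cauchy transform $\lambda$ satisfies $\bar\partial\lambda=h(\cdot,u-\nabla s_0)$. It is holomorphic near the $\zeta_H$ and near $\infty$, where $\lambda=c/\zeta+O(\zeta^{-2})$ for some $c\in V^*$.

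Define $s$ by $h(\cdot,s)=h(\cdot,s_0)+\lambda$. Applying $\bar\partial$ gives $\nabla s=u$, and flatness gives $\nabla\bar\partial s=0$. Therefore
$$\bar\partial\,h(u,s)=h(u,u),\qquad \bar\partial\,h(s,\bar\partial s)=|\bar\partial s|_h^2.\tag{5}$$
Near the $\zeta_H$ and near $\infty$ we also have
$$h(\cdot,\bar\partial s)=\lambda'+\kappa\sum_H\frac{\lambda\circ\pi_H}{\zeta-\zeta_H}.$$

We apply Stokes' theorem to (5). At distance $r$ from $\zeta_H$, formula (2) gives $|u|_h=O(r^{-\kappa})$ and $|\alpha_H|_h=O(r^\kappa)$. It then gives $|s|_h=O(1)$ and $|\bar\partial s|_h=O(r^{\kappa-1})$. So small circles about $\zeta_H$ contribute nothing in the limit.

At infinity, $h(\cdot,\bar\partial s)=-ac/\zeta^2+O(\zeta^{-3})$ and $s=\zeta u/a+o(|\zeta|)$. The second identity in (5) thus gives
$$\int_{\mathbb C}|\bar\partial s|_h^2\,dA=-\pi c(u).$$
Next, $\zeta\,h(u,s_0)=|\zeta|^{2a}\chi(1/\zeta)$, with $\chi$ smooth and $\chi(0)=h_x(u,u)/a$. The mean of $\chi$ on the circle of radius $1/R$ is $\chi(0)+O(R^{-2})$. The first identity in (5) therefore gives $J(R)\to\pi c(u)\le0$. ∎

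**Proposition 2.6.** *For $0\le\kappa<1/\nu$ and every $u\in V$, we have on $X$*
$$|\partial_u^2\phi|\le\frac{1-a}a\,h(u,u)\qquad\text{and}\qquad|\partial\phi(u*u)|\le\frac\nu a\,h(u,u).$$

*Proof.* For $n=1$ these are equalities. Let $n\geq2$. By (1) and continuity, it suffices to prove the first inequality for $\kappa>0$, almost everywhere on the line $x+\mathbb Cu$ of a generic pair.

The function $\eta$ of Lemma 2.5 is smooth away from finitely many points $z_H$, where it is $O(|z-z_H|^{-2\kappa})$. It is $O(|z|^{2a-2})$ at infinity. Applied to the pairs $(x+zu,u)$, the lemma says that the fractional Laplacian $(-\Delta)^a\eta$ is nonnegative away from the $z_H$.

Cut off a test function to the $\varepsilon$-disc about $z_H$ using a rescaled bump function. The result $\chi_\varepsilon$ satisfies $|(-\Delta)^a\chi_\varepsilon|\le C\varepsilon^2(\varepsilon+|z-z_H|)^{-2-2a}$. Hence
$$\int\eta\,(-\Delta)^a\chi_\varepsilon\,dA=O(\varepsilon^{2-2a-2\kappa}).$$
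This tends to $0$, because $\nu>1$ gives $a+\kappa<1$. So $(-\Delta)^a\eta\geq0$ as a distribution on $\mathbb C$.

By the Riesz decomposition theorem [Lan, Ch. I, §6], a nonnegative function with this property that tends to $0$ at infinity is a Riesz potential. That is, for some positive measure $\sigma$,
$$\eta(z)=\int|z-t|^{2a-2}d\sigma(t)\quad\text{almost everywhere.}$$
Put
$$q(z)=\frac{a-1}a\int\frac{|z-t|^{2a}}{(z-t)^2}\,d\sigma(t).$$
Then $|q|\le\frac{1-a}a\eta$. The kernels defining $\eta$ and $q$ are $\partial\bar\partial$ and $\partial^2$ of $|z|^{2a}/a^2$, so $\bar\partial q=\partial\eta$ as distributions.

Let $f(z)=\phi(x+zu)$. By (3), near $z_H$ it has the form $f_0+|z-z_H|^{2-2\kappa}f_1$ with $f_0,f_1$ smooth. So its distributional second derivatives are locally integrable, and $\partial\bar\partial f=\eta$. Thus $\partial^2f-q$ is entire. It tends to $0$ at infinity, so $\partial^2f=q$. ∎

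The constant in Proposition 2.6 blows up as $a\to0$. We now show that this does not happen orthogonally to $E$.

In the chart of Proposition 2.2, write $u'=dF(u)$ and $\|u\|^2=|u|^2+\sum_{i\ge1}|u_i'|_{h^i}^2$. For $H\in\mathcal A_i$ we have $\alpha_H\circ F=e_H\alpha_H$, where $e_H$ is a holomorphic unit. Also $|\alpha_H(y)|\le|\alpha_H|_{h^i}\sqrt{\phi_i}$. Differentiating, we get
$$\alpha_H(u')=e_H\alpha_H(u)+O\big(|u|\,|\alpha_H|_{h^i}\big).\tag{6}$$
From this and a second differentiation we obtain
$$|\alpha_H(u)|\le C|\alpha_H|_{h^i}\|u\|,\qquad|\alpha_H(\partial_u^2F)|\le C|\alpha_H|_{h^i}\|u\|^2.\tag{7}$$

**Lemma 2.7.** *For $\kappa$ in a compact subset of $[0,1/\nu)$ and $x\in X$ with $|x|\le1$, we have uniformly*
$$C^{-1}|u|\le|u|_h\le C\max_H\frac{|\alpha_H(u)|}{|\alpha_H|_h}.$$

*Proof.* We use induction on the rank, the case $n=1$ being clear. By homogeneity and compactness we may work near a point $x_0$ of the unit sphere.

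By (2) and induction, $|u|_h$ is comparable to $\|u\|$. This gives the first inequality, and hence $|\alpha_H|_h\le C$ for all $H$. By (7) it also gives $|\alpha_H|_h\le C|\alpha_H|_{h^i}$ for $H\in\mathcal A_i$. By induction and (6),
$$\|u\|\le C|u|+C\max_{i,\ H\in\mathcal A_i}\frac{|\alpha_H(u)|}{|\alpha_H|_{h^i}}.$$
Since $|u|\le C\max_H|\alpha_H(u)|$, the second inequality follows. ∎

**Lemma 2.8.** *Let $n\ge 2$. There is a constant $C$ such that, for $\kappa<1/\nu$ close to $1/\nu$, every tangent vector $u$ with $h(u,E)=0$ satisfies $|\partial\phi(u*u)|\le C\,h(u,u)$.*

*Proof.* Again we may work in a small neighborhood of a point $x_0$. By Lemma 2.4 we can write $u_0'=tx_0+w$ with $w\in\ker\beta$. By (4), the condition $\partial\phi(u)=0$ reads
$$t\beta(x_0)+h^0(u'_0,y_0)+\sum c_ih^i(u'_i,Z_i)=0 .$$
For $y$ small, this gives $|t|\le C(|w|+\sum|u_i'|_{h^i})$. The form $h^0$ is uniformly positive on $\ker\beta$, which is $h^0$-orthogonal to $x_0$. With Lemma 2.7 for the $W_i$, we get $\|u\|^2\le C\,h(u,u)$.

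Differentiating (4) twice gives
$$\partial_u^2\phi=O(|u|^2)+\sum c_i\big(\partial_{u_i'}^2\phi_i+\partial\phi_i(\partial_u^2F_i)\big).$$
Since $1/\nu<1/\nu_i$, Proposition 2.6 and Lemma 2.7 apply to $W_i$ with uniform constants. The former bounds $|\partial^2_{u_i'}\phi_i|$ by $C\|u\|^2$. The latter and (7) give $|\partial_u^2F_i|_{h^i}\le C\|u\|^2$, while $|\partial\phi_i|_{h^i}=\sqrt{\phi_i}$ is bounded. We conclude by (1). ∎

### 2.4. A contracting flow

In this subsection $n\geq2$. The next lemma will keep the flow away from $\Sigma$. Distances are measured with $h$.

**Lemma 2.9.** *For $0<\kappa<1/\nu$ and $x\in X$, the number $\rho_\kappa(x)=\min_{w\in W\setminus1}d(x,wx)$ is less than $2d(x,\Sigma)$.*

*Proof.* We first show that $d(x,\Sigma)<d(x,0)$. Otherwise the exponential map at $x$ is a holomorphic local isometry $e$ from a ball $\{|z-z_0|<|z_0|\}\subset\mathbb C^n$ to $X$, carrying the position vector to $Z$. By dilation it extends to the half-space $\operatorname{Re}(z,z_0)>0$, with $\phi(e(z))=|z|^2$.

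Now $\phi(x)$ is comparable to $|x|^{2a}$. So on the affine complex hyperplane $z_0+z_0^\perp$, each $\alpha_H\circ e$ is a nowhere vanishing entire function of polynomial growth, hence a constant. Thus $e$ is constant on this hyperplane, which is absurd.

Let $x_0\in\Sigma$ be nearest to $x$. We have just shown that $x_0\neq0$. Let $x'$ be a point close to $x_0$ on a shortest path from $x$, and use the product structure (2). If $W_1$ had rank at least $2$, the first step applied to $W_1$ would give a point of $\Sigma$ nearer to $x'$ than $x_0$ is.

So $V_1$ is a plane cone of angle $2\pi(1-\kappa)$, and a generator $w$ of $W_1$ rotates it by less than $\pi$. Hence $d(x',wx')<2d(x',x_0)$, and so $d(x,wx)<2d(x,x_0)$. ∎

A dot now denotes the derivative in $\kappa$.

**Proposition 2.10.** *There is a smooth family of Riemannian metrics $g_\kappa$ on $S_0$, for $0\le\kappa<1/\nu$, such that $(S_0,g_\kappa)$ is isometric to $S_\kappa$ and*
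$$-\frac{2\nu}a\,g_\kappa\le\dot g_\kappa\le0,\qquad g_\kappa\le Ca\,g_0 .$$

*Proof.* Put $\psi=\dot\phi$, define a vector field $v$ by $h(\cdot,v)=-\frac12\partial\psi$, and consider the flow $\dot x=v(x)$. It is $W$-equivariant. Differentiating the definition of $v$ gives
$$h(u,\nabla_uv)=-\tfrac12\dot h(u,u),\qquad h(u,\bar\partial_uv)=-\tfrac12(\nabla\partial\psi)(u,u),$$
where $\nabla_u$ is the $(1,0)$-derivative. Differentiating the last identity of (1) in $\kappa$ gives $(\nabla\partial\psi)(u,u)=-\partial\phi(u*u)$. So a vector $u$ carried by the flow satisfies
$$\frac d{d\kappa}h(u,u)=\dot h(u,u)+2\operatorname{Re}h(u,\nabla_uv+\bar\partial_uv)=\operatorname{Re}\partial\phi(u*u).\tag{8}$$
From $\partial\phi(E)=a\phi$ we get $\partial\psi(Z)=\psi-\frac\nu a\phi$. Hence, along the flow,
$$\frac d{d\kappa}\phi=\psi+2\operatorname{Re}h(v,Z)=\frac\nu a\,\phi .\tag{9}$$
In particular $a\phi$ is constant on trajectories.

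We show that the flow is complete on $[0,1/\nu)$. Let $x(\kappa)$ be a trajectory and let $\kappa_0>0$ lie in its domain. By Lemma 2.9, choose $r$ with $\rho_{\kappa_0}(x(\kappa_0))<2r<2d(x(\kappa_0),\Sigma)$. The closed $r$-balls about the points of $Wx(\kappa_0)$ form a compact subset of $X$. For $\kappa$ near $\kappa_0$, this set contains the shortest paths realizing $\rho_\kappa(x(\kappa))$.

We can therefore transport these paths by the flow for a short time in both directions. By (8) and Proposition 2.6, $\log\rho_\kappa(x(\kappa))$ is locally Lipschitz, with derivative at most $\nu/(2a)$ in absolute value. So $\rho_\kappa(x(\kappa))$ has a positive lower bound as long as $\kappa$ stays away from $1/\nu$.

On the other hand, (2) shows that $\rho_\kappa(x)\le2d(x,x_0)\to0$ as $x\to x_0\in\Sigma\setminus0$, locally uniformly in $\kappa$. Together with the constancy of $a\phi$, this keeps the trajectory in a compact subset of $X$ during compact time intervals. So the flow is complete.

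The flow maps $S_0$ diffeomorphically onto a level set of $\phi$. With the metric $h/\phi$, this level set is isometric to $S_\kappa$. Let $g_\kappa$ be the pulled back metric. By (8) and (9),
$$\dot g_\kappa(u,u)=\frac1\phi\Big(\operatorname{Re}\partial\phi(u*u)-\frac\nu a\,h(u,u)\Big),$$
so Proposition 2.6 gives the first two inequalities.

A vector tangent to a level set has the form $u=u^\perp+itE$, with $t$ real and $h(u^\perp,E)=0$. Then $\partial\phi(u*u)=\partial\phi(u^\perp*u^\perp)-t^2\nu a\phi$. By Lemma 2.8, $\dot g_\kappa\le(C-\nu/a)g_\kappa$ near $1/\nu$. Since $\dot a=-\nu$, integration gives the last inequality. ∎

### 2.5. Nonpositive curvature

We use the following result. It is due to Bowditch [Bo1] for compact spaces. For complete spaces it is the generalized Hadamard–Cartan theorem of [AKP, Ch. 9], together with the lemma used to prove it.

**Theorem 2.11.** *Let $M$ be a complete, locally CAT(1) length space.*

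1. *Suppose a loop is null-homotopic through loops of length at most $\ell'<2\pi$. Then it is majorized by a convex region of the unit sphere. In particular it is null-homotopic through loops no longer than itself.*
2. *If every loop of length less than $2\pi$ is null-homotopic through such loops, then $M$ is CAT(1).*

**Theorem 2.12.** *For $0\le\kappa<1/\nu$, the cone $\widehat V$ is CAT(0).*

*Proof.* By Berestovskii's theorem [BH, II.3.14], we must show that $\widehat S_\kappa$ is CAT(1). We use induction on $n$. For $n=1$ this space is a line.

Let $n\geq2$. By Lemma 2.3 and induction, every $\widehat S_\kappa$ is locally isometric to the link of a CAT(0) cone, so it is locally CAT(1). It is simply connected, because every loop is uniformly close, hence homotopic, to a loop in the universal cover of $S_\kappa$.

By Proposition 2.10, the $\widehat S_\kappa$ are a single space with a family of bi-Lipschitz equivalent length metrics $d_\kappa$. These metrics are nonincreasing in $\kappa$, and $d_\kappa\le C\sqrt a\,d_0$.

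Let $\gamma$ be a loop of $d_{\kappa_0}$-length $\ell$, with $0<\ell<2\pi$. Say that $\kappa\geq\kappa_0$ is *good* if $\gamma$ is null-homotopic through loops of $d_\kappa$-length at most $\ell$. A piecewise geodesic null-homotopy of $\gamma$ consists of loops of bounded length. Hence some $\kappa_1$ close to $1/\nu$ is good.

Choose $\lambda>1$ with $\lambda\ell<2\pi$. Divide $[\kappa_0,\kappa_1]$ into finitely many intervals $[\kappa,\kappa']$ with $d_\kappa\le\lambda d_{\kappa'}$. If $\kappa'$ is good, then $\gamma$ is null-homotopic through loops of $d_\kappa$-length at most $\lambda\ell$. By monotonicity, the $d_\kappa$-length of $\gamma$ itself is at most $\ell$. So $\kappa$ is good, by Theorem 2.11(1).

It follows that $\kappa_0$ is good, and Theorem 2.11(2) applies. ∎

The case $\kappa=0$ is the statement of the introduction. It extends to reducible groups by taking products.

## 3. The hyperbolic range and the curve graph

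We now move $\kappa$ past the critical value and apply the resulting geometry to parabolic subgroups. We assume $n\geq2$.

### 3.1. A CAT(−1) space

By Lemma 2.4 and Theorem 2.1, we can fix $\kappa\in(1/\nu,\kappa^+)$ such that $\phi<0$ on $V\setminus0$ and $h$ has signature $(n-1,1)$. The form $-h/\phi$ on the $h$-orthogonal complement of $E$ descends to a complex hyperbolic metric on $\mathbb P(X)$.

In (2) we have $h^0(x_0,x_0)=a^2\phi(x_0)<0$. So $c_i>0$, and $h^0$ is positive on the $h^0$-orthogonal complement $V_0'$ of $x_0$. The slice $y_0\in V_0'$ identifies a neighborhood of $[x_0]$ with a ball about the vertex of the cone $V_0'\times\prod V_i$. After rescaling this cone, the metric in its flat coordinates $c$ is
$$\frac{|dc|^2}{1-|c|^2}+\frac{|(dc,c)|^2}{(1-|c|^2)^2}.\tag{10}$$
Thus $\mathbb P(X)$ has finite volume, and its completion is $\mathbb P(V)$.

Let $Y$ be the completion of the universal cover of $\mathbb P(X)$. Points added in a completion are called *singular*, and the others *regular*.

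The kernel of $\pi_1(X)\to\pi_1(\mathbb P(X))$ is generated by a loop that links every hyperplane once. Loops near $x_0$ do not link the hyperplanes that miss $x_0$. So local fundamental groups still inject. Consequently each point of $Y$ has a neighborhood of the form
$$U=\{c\in\widehat C\mid|c|<\varepsilon\},\qquad\widehat C=V_0'\times\prod\widehat V_i,$$
with the length metric $d$ defined by (10). The cone $\widehat C$ is CAT(0) by Theorem 2.12.

**Lemma 3.1.** *Small balls about the vertex of $(U,d)$ are CAT(−1).*

*Proof.* We imitate the projective model of complex hyperbolic space. Write $e^{i\theta}c$, for $\theta\in\mathbb R$, for the isometric flow on $\widehat C$ given by scalar multiplication in flat coordinates. Put $\langle c,c'\rangle=|c||c'|\cos\angle(c,c')$. The function $-\langle\cdot,c'\rangle$ is $|c'|$ times a Busemann function, so it is convex and $|c'|$-Lipschitz.

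For $p=(y,c)$ and $q=(y',c')$ in $\mathbb C\times\widehat C$, put
$$L(p,q)=\operatorname{Re}(y\bar y')-\langle c,c'\rangle,\qquad K(p,q)=\max_{|\theta|\le\pi}L(p,e^{i\theta}q).$$
We restrict to the convex cone where $|c|$ and $|\operatorname{Im}y|$ are less than $\varepsilon\operatorname{Re}y$, with $\varepsilon$ small. There the maximum is attained only at small $\theta$. So $K$ is symmetric and is unchanged by small rotations of either variable. It is also convex and positively homogeneous in each variable.

The point $(y,c)$ represents $y^{-1}c\in U$, and we normalize it by $L(p,p)=1$. Then $K(p,q)\geq1$ depends only on the points represented, and we write $K=\cosh D$. Since $\angle(c,e^{i\theta}c)\le|\theta|$, we have
$$L(p,e^{i\theta}p)\le\cos\theta.\tag{11}$$
In particular $D(p,p)=0$.

*Step 1: $D\le d$.* Fix $q$, and let $p$ be a regular point at which $K(\cdot,q)$ is differentiable. In flat coordinates, write the differential as $L(g,\cdot)$. For some $\theta$, the convex function $L(\cdot,e^{i\theta}q)$ touches $K(\cdot,q)$ from below at $p$. Hence $g=(e^{i\theta}y',g')$ with $|g'|\le|c'|$, and so $L(g,g)\geq1$.

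Homogeneity and rotation invariance give $L(g,p)=K$ and $L(g,ip)=0$. On the orthogonal complement of $p$ and $ip$, the metric (10) is $-L$. So the gradient of $K$ has squared norm $K^2-L(g,g)\le K^2-1$ almost everywhere. Thus $D(\cdot,q)$ is $1$-Lipschitz.

*Step 2: for fixed $p$, we have $d(p,q)\le D(p,q)$ for all $q$ near $p$.* If $p$ is the vertex, use the radial path. Otherwise Lemma 2.3 identifies $\widehat C$ near $c$ with a product of cones $\mathbb C\times\widehat C'$. Here $c=(|c|,0)$, and dilations and rotations act diagonally.

By continuity we may assume that $c'=(w,c'')$ is regular. By (11), the maximizing $\theta$ tends to $0$ as $q\to p$, and for such $\theta$ we have $\langle c,e^{i\theta}c'\rangle=|c|\operatorname{Re}(e^{i\theta}w)$. So $D(p,q)$ is the usual distance in the complex hyperbolic plane spanned by $c$ and $c''$. The geodesic of that plane lifts to a path from $p$ to $q$ of the same length.

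*Step 3: comparison.* Given two points close to the vertex, choose normalized representatives $p,q$ with $L(p,q)=K(p,q)=\cosh\ell$. The segment $[p,q]$ in $\mathbb C\times\widehat C$ spans a flat sector, in which positive linear combinations make sense. If $\ell>0$, the points
$$\gamma(t)=\frac{\sinh(\ell-t)\,p+\sinh(t)\,q}{\sinh\ell},\qquad0\le t\le\ell,$$
are normalized. Convexity and homogeneity give, for every $z$,
$$K(z,\gamma(t))\le\frac{\sinh(\ell-t)\,K(z,p)+\sinh(t)\,K(z,q)}{\sinh\ell}.\tag{12}$$
Applying (12) twice gives $D(\gamma(s),\gamma(t))\le|s-t|$. By Step 2, $\gamma$ has $d$-length at most $\ell$. If $\ell=0$, the same argument applies to the segment $[p,q]$ itself.

With Step 1, we get $d=D$ near the vertex, and $\gamma$ is a geodesic. Now (12) is the CAT(−1) comparison inequality. It also shows that these geodesics are unique and that small balls are convex. ∎

**Theorem 3.2.** *The space $Y$ is CAT(−1), and $B$ acts on it by isometries with compact quotient $\mathbb P(V)/W$.*

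*Proof.* The space $Y$ is complete, and it is locally CAT(−1) by Lemma 3.1. It is simply connected by the argument used for $\widehat S_\kappa$. So the Cartan–Hadamard theorem [BH, II.4.1] applies.

Scalar multiplication lifts to an action of $\mathbb C$ on $\widetilde X$ that commutes with $B$. The regular part of $Y$ is $\widetilde X/\mathbb C$, and its metric is $B$-invariant. The description of the quotient follows from the local models. ∎

### 3.2. Parabolic closures and intersections

The principal $\mathbb C$-bundle $\widetilde X\to\widetilde X/\mathbb C$ extends $B$-equivariantly over $Y$, since local sections of $V\setminus0\to\mathbb P(V)$ trivialize it near every point. Let $B_p$ be the group of elements that fix $p\in Y$ and act trivially on the fiber over $p$.

**Lemma 3.3.**

1. *The groups $B_p$ are exactly the proper parabolic subgroups of $B$.*
2. *If $g\in B_p$ fixes $q$, then $g\in B_q$. If $g$ fixes $p$ and $g^m\in B_p$ with $m\neq0$, then $g\in B_p$.*
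3. *There is $\varepsilon>0$ such that, for each ball of radius $\varepsilon$, the groups $B_q$ of its points lie in a common proper parabolic subgroup.*

*Proof.* A point of the extended bundle is a point $x_0\neq0$ together with a component of the preimage of $U\cap X$, where $U$ is a small ball about $x_0$. This gives (1).

An element $g$ fixing $p$ translates the fiber by some $\tau\in\mathbb C$, and $e^\tau$ is an eigenvalue of the image of $g$ in $W$. So $\tau$ is locally constant on the fixed set of $g$. This set is convex, so $\tau$ is constant on it. As $g^m$ translates the fiber by $m\tau$, we get (2).

Finally, $B_q\subset B_p$ for $q$ in a ball about $p$ whose radius depends only on the image of $p$ in $\mathbb P(V)$. Compactness of $\mathbb P(V)$ gives (3). ∎

For a proper parabolic subgroup $P$, the set $Y_P=\{p\mid P\subset B_p\}$ is therefore the fixed set of $P$. It is nonempty, closed and convex.

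We use two elementary facts from [GM, §2]. The parabolic subgroups of $B$ contained in a parabolic subgroup $Q$ are the parabolic subgroups of $Q$. The parabolic subgroups of a product are the products of parabolic subgroups.

We can now recover the results of [GM, Gar], with no special treatment of $G_{31}$.

**Corollary 3.4.** *Every intersection of parabolic subgroups is parabolic. Hence every $g\in B$ has a parabolic closure $\mathrm{PC}(g)$. Moreover $\mathrm{PC}(g^m)=\mathrm{PC}(g)$ for $m\neq0$.*

*Proof.* Rank $1$ is trivial. By induction, the statements hold inside every proper parabolic subgroup.

Given $p,q\in Y$, choose points $p=p_0,\dots,p_l=q$ on $[p,q]$ at consecutive distances less than $\varepsilon$. By Lemma 3.3(2), $B_p\cap B_q=\bigcap_jB_{p_j}$. By Lemma 3.3(3), each successive intersection takes place in a proper parabolic subgroup, so it is parabolic. Arbitrary intersections reduce to finite ones, since strict inclusion lowers the rank.

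Suppose $g^m\in B_q$. Then $g$ has a finite orbit, so it fixes a point $p$. By Lemma 3.3(2), $g\in B_p$, and $g^m\in B_{p_j}$ for all $j$. The induction hypothesis gives $g\in B_{p_j}$ for successive $j$, so $g\in B_q$. ∎

### 3.3. Hyperbolicity of the curve graph

Assume now $n\geq3$. The singular set $Y^s$ of $Y$ is the union of the $Y_P$ over the vertices $P$ of $\Gamma$. We view $\Gamma$ as $Y$ with these convex sets coned off, in the spirit of [KR].

**Lemma 3.5.**

1. *If $P$ and $Q$ are adjacent, then $Y_P\cap Y_Q\neq\varnothing$.*
2. *The vertices $P$ for which $Y_P$ meets a given $\varepsilon$-ball form a set of diameter at most $3$ in $\Gamma$.*
3. *The graph $\Gamma$ is connected.*
4. *There is a map $f:Y\to\Gamma$ with $d_\Gamma(f(p),f(q))\le Cd(p,q)+C$ for all $p,q$, and $d_\Gamma(f(p),P)\le3$ for $p\in Y_P$.*

*Proof.* (1) This is clear if one group contains the other. If they commute, then $Q$ preserves $Y_P$. So it fixes the projection to $Y_P$ of any point of $Y_Q$.

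(2) These vertices lie in one proper parabolic subgroup. Each of them lies in one of its irreducible factors, and these factors are pairwise adjacent.

(3) The open $\varepsilon/2$-neighborhood of $\mathbb P(\Sigma)$ is connected, since $n\geq3$. It contains a generic projective line, obtained by perturbing a line in some $\mathbb P(H)$. By Zariski's theorem, the fundamental group of its regular part surjects onto $\pi_1(\mathbb P(X))$. So its preimage $\mathcal N\subset Y$ is connected.

To $p\in\mathcal N$ attach the component of $\Gamma$ containing the vertices $P$ with $d(p,Y_P)<\varepsilon/2$. By (2), this is well defined and locally constant. Every component arises in this way, so there is only one.

(4) Choose a vertex $P_0$ and a compact set $T$ of regular points whose translates cover $Y\setminus\mathcal N$. Choose $0<\delta<\varepsilon/2$ with $d(T,Y^s)>3\delta$. Put
$$\Phi(p)=\{P\mid d(p,Y_P)<\varepsilon/2\}\cup\{gP_0g^{-1}\mid p\in gT\}.$$
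This set is nonempty and depends equivariantly on $p$.

The image of $B$ in $\operatorname{Isom}(Y)$ acts properly on the regular part. The kernel acts trivially on $\Gamma$, since $Y_P$ determines $P$. So, by (2) and (3), the union of the $\Phi(p)$ over a compact set of regular points is bounded.

Consider a ball of radius $\delta$. If its center is within $2\delta$ of $Y^s$, it misses the translates of $T$, and (2) bounds the diameter of its image under $\Phi$. Otherwise it has a translate in a fixed compact set of regular points. The images of all $\delta$-balls thus have uniformly bounded diameter, and any choice $f(p)\in\Phi(p)$ has the required properties. ∎

**Theorem 3.6.** *The curve graph $\Gamma$ is connected, Gromov hyperbolic and of infinite diameter.*

*Proof.* Connectedness is Lemma 3.5(3).

*Hyperbolicity.* We use the criterion of Masur–Schleimer and Bowditch [Bo2, Proposition 3.1]. It says that a connected graph is hyperbolic if there are connected subgraphs $\mathcal L(P,Q)$ containing $P$ and $Q$ such that:

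- $\mathcal L(P,Q)$ lies in a uniform neighborhood of $\mathcal L(P,R)\cup\mathcal L(R,Q)$, for all vertices $P,Q,R$;
- $\mathcal L(P,Q)$ has uniformly bounded diameter when $d_\Gamma(P,Q)\le1$.

Choose $y_P\in Y_P$ for each vertex. Let $\mathcal L(P,Q)$ be a neighborhood of $f([y_P,y_Q])$ of fixed large radius. By Lemma 3.5(4), it is connected and contains $P$ and $Q$. The first condition follows from the same lemma, because triangles in $Y$ are uniformly thin.

If $d_\Gamma(P,Q)\le1$, pick $y\in Y_P\cap Y_Q$. Then $[y_P,y_Q]$ is uniformly close to $[y_P,y]\cup[y,y_Q]$, which lies in $Y_P\cup Y_Q$ by convexity. Lemma 3.5(4) gives the second condition.

*Infinite diameter.* The developing map to complex hyperbolic space extends continuously to $Y$. Each singular point is fixed by a loop around a hyperplane, whose holonomy is a nontrivial complex reflection because $0<\kappa<1$. So $Y^s$ develops into a countable union of complex hyperplanes, and almost every geodesic of $\mathbb P(X)$ is defined for all time.

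Since $\mathbb P(X)$ has finite volume, Poincaré recurrence gives a geodesic ray $\gamma$ in $Y$, a number $r>0$, and times $t_j\to\infty$ with $d(\gamma(t_j),Y^s)>r$.

By CAT(−1) comparison there is $s>0$ with the following property. If two points project to $\gamma$ before $\gamma(t-s)$ and after $\gamma(t+s)$, then the geodesic joining them passes within $r$ of $\gamma(t)$. Passing to a subsequence, we may assume $t_{j+1}>t_j+s$.

Each $Y_P$ is a convex subset of $Y^s$. Its projection to $\gamma$ is therefore an interval containing at most two of the points $\gamma(t_j)$. By Lemma 3.5(1), adjacent vertices give overlapping intervals. By cocompactness, $Y^s$ comes within bounded distance of every point of $\gamma$, so these intervals occur arbitrarily far along $\gamma$. Hence $\Gamma$ is unbounded. ∎
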